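\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Mod}{\hbox{-}\mathrm{Mod}}
\newcommand{\fmod}{\hbox{-}\mathrm{mod}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
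\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\tF}{\widetilde{\mathcal F}}
\newcommand{\fm}{\mathfrak m}

\begin{document}
\title{\bf Generic modules for the category of modules filtered by an arbitrary finite set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{}
\footnote{2020 \emph{Mathematics Subject Classification}: 16G60, 16G70, 14H60.}
\footnote{\emph{Keywords and phrases}: generic modules, filtered modules, tame categories, almost split sequences, elliptic curves.}

\begin{abstract}
Let $\Delta$ be any finite set of finite-dimensional modules over a finite-dimensional algebra over an algebraically closed field. We show that the category of direct summands of $\Delta$-filtered modules is tame if and only if it is generically tame. In that case, each generic module is the generic fibre of a family of homogeneous tubes over a curve, and these families contain almost all the indecomposables of each dimension. Bautista, P\'erez and Salmer\'on proved this for homological systems. The curves have genus at most one. They are rational if no member of $\Delta$ has self-extensions, while every elliptic curve occurs for a suitable $\Delta$ with two members.
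\end{abstract}

\section{Introduction}

We fix an algebraically closed field $k$, of any characteristic, and a finite-dimensional $k$-algebra $\Lambda$. For a $k$-algebra $R$, we write $R\Mod$ for the category of all left $R$-modules and $R\fmod$ for that of the finite-dimensional ones. The \emph{endolength} of a module is its length over its endomorphism algebra, and the module is \emph{endofinite} if this length is finite. A \emph{generic} module is an indecomposable endofinite module of infinite dimension. For an indecomposable endofinite module $G$, we consider the division algebra
$$K_G:=\End_\Lambda(G)/\rad\End_\Lambda(G).$$

Crawley-Boevey showed in \cite{CB2} that the generic modules detect the tameness of $\Lambda$ and account for its one-parameter families. Bautista, P\'erez and Salmer\'on obtained in \cite{BPS2} the same conclusions for the modules filtered by a homological system, that is, by a finite preordered set of indecomposables in which morphisms go weakly upwards and extensions go strictly upwards. Our purpose is to remove these conditions altogether.

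\begin{definition}
Let $\Delta$ be a finite set of finite-dimensional $\Lambda$-modules. The category $\tF(\Delta)$ consists of the modules having a finite filtration whose factors are (possibly infinite) direct sums of members of $\Delta$, and $\cF(\Delta)$ consists of its finite-dimensional objects. We denote by $\tC(\Delta)$ and $\cC(\Delta)$ their closures under direct summands. Both are closed under extensions.

A \emph{generic module for $\cC(\Delta)$} is a generic module in $\tC(\Delta)$. We call $\cC(\Delta)$ \emph{generically tame} if there are finitely many isoclasses of such modules in each endolength.
\end{definition}

A \emph{curve algebra} is the coordinate ring of a smooth irreducible affine curve over $k$. It is \emph{rational} if it has the form $k[x]_f$. The expression \emph{almost all} allows finitely many exceptions, up to isomorphism.

\begin{definition}\label{D:tame}
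The category $\cC(\Delta)$ is \emph{tame} if, for each $d$, there are finitely many curve algebras $\Gamma_i$ and $\Lambda$-$\Gamma_i$-bimodules $Z_i$, free of finite rank over $\Gamma_i$, such that almost all $d$-dimensional indecomposables of $\cC(\Delta)$ have the form $Z_i\otimes_{\Gamma_i}S$ with $S$ simple. It is \emph{rationally tame} if the $\Gamma_i$ can be chosen rational; this is the notion called tameness in \cite{BPS1,BPS2}.

It is \emph{wild} if some $\Lambda$-$k\langle x,y\rangle$-bimodule, free of finite rank on the right, gives a functor $k\langle x,y\rangle\fmod\to\cC(\Delta)$ which preserves indecomposability and isoclasses.
\end{definition}

In the following three statements, $\Delta$ is an arbitrary finite subset of $\Lambda\fmod$.

\begin{theorem}\label{T:structure}
Suppose that $\cC(\Delta)$ is not wild, and let $G$ be a generic module for $\cC(\Delta)$. Then $K_G$ is the field of fractions of a curve algebra $\Gamma_G$, and there is a $\Lambda$-$\Gamma_G$-bimodule $Z_G$ with the following properties.
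\begin{enumerate}
\item $Z_G$ is free over $\Gamma_G$, its rank is the endolength of $G$, and $G\cong Z_G\otimes_{\Gamma_G}K_G$.
\item $Z_G\otimes_{\Gamma_G}-$ maps $\Gamma_G\Mod$ into $\tC(\Delta)$, preserving indecomposability and isoclasses.
\item It maps the almost split sequences of $\Gamma_G\fmod$ to almost split sequences of $\cC(\Delta)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T:main}
The following are equivalent.
\begin{enumerate}
\item $\cC(\Delta)$ is generically tame.
\item $\cC(\Delta)$ is tame.
\item $\cC(\Delta)$ is not wild.
\item $K_G$ is commutative for every generic module $G$ for $\cC(\Delta)$.
\end{enumerate}
If they hold then, for each $d$, almost all indecomposables of $\cC(\Delta)$ of dimension at most $d$ have the form $Z_G\otimes_{\Gamma_G}N$, where $G$ is a generic module for $\cC(\Delta)$ of endolength at most $d$ and $N\in\Gamma_G\fmod$ is indecomposable.
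\end{theorem}

\begin{theorem}\label{T:genus}
In the situation of (\ref{T:structure}), the following holds.
\begin{enumerate}
\item The field $K_G$ has genus at most one.
\item If $\Ext^1_\Lambda(B,B)=0$ for each $B\in\Delta$, then $\Gamma_G$ is rational. For such a set $\Delta$, tameness and rational tameness coincide.
\end{enumerate}
Moreover, for every elliptic curve $E$, there are an algebra $\Lambda$ and a set $\Delta$ of two modules such that $\cC(\Delta)$ is generically tame, is not rationally tame, and has a generic module $G$ with $K_G\cong k(E)$.
\end{theorem}

In (\ref{T:genus})(2), nothing is required of the morphisms or extensions between different members of $\Delta$. The members of a homological system have no self-extensions, and for them $\cF(\Delta)$ and $\tF(\Delta)$ are closed under direct summands, see \cite[(7.1)]{BPS2}. So we recover \cite[(1.4) and (1.5)]{BPS2}. The last part of (\ref{T:genus}) explains why arbitrary curves are allowed in (\ref{D:tame}).

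Every contravariantly finite resolving subcategory of $\Lambda\fmod$ has the form $\cC(\Delta)$, by \cite[(3.8)]{AR}. We single out one case.

\begin{corollary}\label{C:Gorenstein}
If $\Lambda$ is Iwanaga--Gorenstein, its category of finite-dimensional Gorenstein projective modules is tame if and only if there are finitely many isoclasses of generic Gorenstein projective modules in each endolength.
\end{corollary}

We do not know whether genus one occurs in this case. The finiteness of $\Delta$ is necessary for the last assertion of (\ref{T:main}), see (\ref{R:infinite}).

The proofs in \cite{CB1,CB2,BPS1,BPS2} rest on the reduction algorithm of \cite{D}, and those in \cite{BPS1,BPS2} use induction along the preorder. We use no reductions. In \S3, we describe the modules over a function field by regarding them as endofinite $\Lambda$-modules, and in \S4 we deduce the almost split property. In \S5, we deal with the two main difficulties. A module of dimension $d$ in $\cC(\Delta)$ is a summand of a module with a filtration of unknown length, so we do not know beforehand that these modules form a constructible set. Also, a generic module is not known beforehand to have finite-dimensional specializations. The genus is studied in \S6, and the proofs are assembled in \S7.

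Several of our tools have precedents. Curves of modules and their generic fibres are used by Schlegel in \cite{S} for Brauer--Thrall problems in constructible subcategories. Self-extensions coming from derivations are compared with Auslander--Reiten theory in \cite{CCWX}. The wild configuration in (\ref{P:wild}) is modelled on the invariant subspace problem, see \cite{RS}, and we use ultraproducts as in \cite{JL}. The genus bound is suggested by the representation type of vector bundles on curves \cite{At,DG}, and our example uses an embedding of sheaves into modules like that of \cite{ACK}.

\section{Endofinite modules and triangular families}

From now on, $\cC=\cC(\Delta)$, $\tC=\tC(\Delta)$, and $T$ is the direct sum of the members of $\Delta$. Unadorned tensor products are over $k$, and $D=\Hom_k(-,k)$. A \emph{function field} is a finitely generated extension of $k$ of transcendence degree one. The tensor product of two function fields is a Dedekind domain. Pushouts and pullbacks of an extension class $\eta$ are written $f\eta$ and $\eta g$.

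For a commutative $k$-algebra $R$, an \emph{$R$-family} is a module over $\Lambda_R=\Lambda\otimes R$ which is free of finite rank over $R$. Subscripts denote extension of scalars. The family is \emph{constant} if it is isomorphic to $P_R$ with $P\in\Lambda\fmod$. \emph{Morphisms} of families are $\Lambda_R$-linear, and unadorned $\Hom$ and $\Ext$ refer to them. A \emph{$\Lambda$-map} is only required to be $\Lambda$-linear, and \emph{$\Lambda$-split} means split by a $\Lambda$-map. For a field $L\supseteq k$, we denote by $\cC_L$ the category attached to the $\Lambda_L$-modules $B_L$, with $B\in\Delta$. We often use \emph{generic base change}: over a noetherian domain, after inverting a non-zero element, $\Hom$ and $\Ext^1$ of two given families are free and commute with base change.

\begin{remark}\label{R:endofinite}
We recall the following from \cite[\S4]{CB3} and \cite{KS}. An endofinite module is pure-injective, its endomorphism algebra has nilpotent radical, and it is a direct sum of copies of finitely many indecomposable endofinite modules. An indecomposable endofinite module $G$ has local endomorphism algebra, and any product of copies of $G$ is a direct sum of copies of $G$.

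For such a $G$ and an endofinite $X$, let $V_G(X)$ be the quotient of $\Hom_\Lambda(G,X)$ by the maps which are not split monomorphisms. This is a functor to $K_G$-vector spaces, and the dimension of $V_G(X)$ is the multiplicity of $G$ in $X$. A $\Lambda$-map is \emph{radical} if it is killed by every $V_G$, that is, if none of its components between indecomposable summands is invertible. We write $\rad(X,Y)$ for the space of these maps. The ideal $\rad(X,X)$ is nilpotent.
\end{remark}

\begin{lemma}\label{L:ML}
Let $P_0$ be a finite-dimensional submodule of an endofinite module $G$. There is a finite-dimensional submodule $P\supseteq P_0$ such that every $\Lambda$-map $P\to G$ agrees on $P_0$ with an endomorphism of $G$.
\end{lemma}

\begin{proof}
The algebra $\End_\Lambda(G)$ is the inverse limit of the finite length $\End_\Lambda(G)$-modules $\Hom_\Lambda(P,G)$. By \cite[III.7.4]{Bo}, its image in $\Hom_\Lambda(P_0,G)$ is the intersection of their images, and this intersection is attained.
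\end{proof}

\begin{definition}\label{D:algebraic}
A generic module $G$ is \emph{algebraic} if $K=K_G$ is a function field. Then $K$ has Hochschild dimension one, because $K\otimes K$ is Dedekind, so $\End_\Lambda(G)\to K$ splits as a morphism of algebras. We fix a splitting. This makes $G$ a $K$-family whose rank is its endolength.

For a $k$-embedding $\lambda:K\to L$ in a field, let $\fm_\lambda$ be the kernel of $K\otimes L\to L$. We have the $L$-families
$$G_\lambda[r]:=G\otimes_K(K\otimes L)/\fm_\lambda^r,\qquad G_\lambda:=G_\lambda[1].$$
We denote by $\xi$ the class of a sequence $0\to G_\lambda\to G_\lambda[2]\to G_\lambda\to0$ induced by a basis of $\fm_\lambda/\fm_\lambda^2$. It is $\Lambda$-split, and it is non-zero, as we see by applying $V_G$.
\end{definition}

If the indecomposable summands of the endofinite modules $X$ and $Y$ are algebraic, we can write $X=\bigoplus_GG\otimes_{K_G}V_G(X)$, and likewise for $Y$. Every $\Lambda$-map $f:X\to Y$ is then the sum of $\bigoplus_G1\otimes V_G(f)$ and a radical map.

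\begin{lemma}\label{L:summands}
Let $L$ be a function field, $X$ an $L$-family, and $G$ an indecomposable summand of the $\Lambda$-module $X$. Either $G$ is algebraic and $V_G(X)$ is a $K_G\otimes L$-module of finite length, or $G$ is finite-dimensional and $G_L$ is a summand of the family $X$.
\end{lemma}

\begin{proof}
Evaluation at a non-zero element of $G$ killed by $\rad(G,G)$ identifies $V_G(X)$ with an $L$-subquotient of $X$. So $K_G^{op}$ embeds in a matrix algebra over $L$. By Kaplansky's theorem, $K_G$ is finite over its centre, and this centre embeds in a finite extension of $L$. By Tsen's theorem, $K_G$ is a function field or $K_G=k$.

In the second case $G$ is finite-dimensional. A splitting $G\to X\to G$ induces $\Lambda_L$-linear maps $G_L\to X\to G\otimes DL$. Their composite is an element of $\End_\Lambda(G)\otimes DL$ with non-zero image in $K_G\otimes DL$. Composing it with a suitable $L$-linear map $DL\to L$, we get an automorphism of $G_L$.
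\end{proof}

For an $R$-family $Z$, put $Z^\vee=\Hom_R(Z,R)$ and $\cK(Z)=Z^\vee\otimes_\Lambda Z$. For any $R$-modules $N$ and $N'$, we have
\begin{equation}\label{E:K}
\Hom_\Lambda(Z\otimes_RN,Z\otimes_RN')=\Hom_{R\otimes R}(\cK(Z),\Hom_k(N,N')).
\end{equation}
Given a basis $z_1,\dots,z_d$ of $Z$, the $(i,j)$ entry of a $\Lambda$-map $N^d\to N'^d$ is its value at $z_i^\vee\otimes z_j$.

\begin{definition}\label{D:triangular}
A non-zero family $Z$ is \emph{triangular} if, for some basis, the following identities hold in $\cK(Z)$: the element $z_i^\vee\otimes z_j$ is zero for $i>j$, the element $e=z_i^\vee\otimes z_i$ is independent of $i$, and $re=er$ for $r\in R$. We then put $\overline\cK(Z)=\cK(Z)/Re$. Evaluation $\cK(Z)\to R$ shows that $\cK(Z)\cong R\oplus\overline\cK(Z)$.
\end{definition}

Equivalently, every $\Lambda$-map $f:N^d\to N'^d$ is upper triangular, and all its diagonal entries equal one $R$-linear map $\overline f$. It suffices to check this for $N=R$ and $N'=DR$, since then (\ref{E:K}) equals $D\cK(Z)$. For a triangular $Z$, the morphism $\End_\Lambda(Z\otimes_RN)\to\End_R(N)$ is onto with nilpotent kernel, and $Z\otimes_R-$ preserves indecomposability and isoclasses on all of $R\Mod$.

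\begin{remark}\label{R:realization}
An algebraic module $G$ is a triangular $K_G$-family: take a basis adapted to a composition series over $\End_\Lambda(G)$. Triangularity over a finitely generated algebra amounts to finitely many identities. Hence $G=Z\otimes_\Gamma K_G$ for a triangular family $Z$ over a curve algebra $\Gamma$ with $\Frac\Gamma=K_G$. We call $Z$ a \emph{realization} of $G$. Two realizations agree after localization. For a closed point $c$, with maximal ideal $\fm_c$, we put $Z_c[r]=Z\otimes_\Gamma\Gamma/\fm_c^r$ and $Z_c=Z_c[1]$.
\end{remark}

\begin{definition}
Put $R_0=k[x,y,z]/(x,y,z)^2$. Let $\Omega\supseteq k$ be an algebraically closed field, and $\cD$ a full subcategory of $\Omega$-families closed under extensions and summands. We call $\cD$ \emph{small} if there is no family over $R_0\otimes\Omega$ which is triangular relative to the ground field $\Omega$ and whose closed fibre lies in $\cD$.
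\end{definition}

\begin{lemma}\label{L:notsmall}
If $\cC$ is not small, then all four conditions of (\ref{T:main}) fail.
\end{lemma}

\begin{proof}
Let $Z$ be a triangular $R_0$-family with closed fibre in $\cC$. For a $k\langle x,y\rangle$-module $N$, let $x,y,z\in R_0$ act on $N^2$ by the strictly upper triangular matrices with entries $x,y,1$, and put $F(N)=Z\otimes_{R_0}N^2$. This is an extension of direct sums of copies of the closed fibre, so it lies in $\tC$, and in $\cC$ if $N$ is finite-dimensional. Any $\Lambda$-map $F(N)\to F(N')$ is upper triangular, with a single $k\langle x,y\rangle$-linear map on the diagonal. So $\cC$ is wild.

The one-dimensional modules $N$ give a family of pairwise non-isomorphic indecomposables over the affine plane. For dimension reasons, finitely many families over curves cannot contain almost all of them. The modules $N=k(x)$, with $y$ acting by a scalar, give infinitely many generic modules of bounded endolength. Finally, if $N$ is the skew field of fractions of the Weyl algebra, then $F(N)$ is generic and $K_{F(N)}\cong N^{op}$.
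\end{proof}

\begin{remark}\label{R:ultra}
Assume that $\cC$ is small. Then $\cC_\Omega$ is small for every algebraically closed $\Omega\supseteq k$. Indeed, a triangular family with closed fibre in $\cC_\Omega$ is witnessed by a solution of a finite system of polynomial equations over $k$, and we apply the Nullstellensatz.

Let $\cU$ be an ultrafilter and $\Omega=k^{\cU}$ the ultrapower. The $\Omega$-families of rank $d$ are the ultraproducts of $d$-dimensional $\Lambda$-modules. Let $\cC^{\cU}$ consist of those which are ultraproducts of modules in $\cC$. By \L o\'s's theorem, $\cC^{\cU}$ is closed under extensions and summands and is small. It contains $\cC_\Omega$.

If $Z$ is a realization of $G$ over $\Gamma$, the $k$-morphisms $\lambda:\Gamma\to\Omega$ are the ultraproducts of closed points $c_i$. Such a $\lambda$ is injective iff $c_i$ is not constant on a set of $\cU$. In that case, $G_\lambda[r]$ is the ultraproduct of the modules $Z_{c_i}[r]$.
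\end{remark}

\section{Families over a function field}

For a function field $L$, put $A=L\otimes L$, and let $I$ be the kernel of the multiplication $A\to L$. The $I$-adic completion of $A$ is $\widehat A=L[[\varpi]]$, where $\varpi=t\otimes1-1\otimes t$ for a separating element $t$.

For an $A$-module $H$, let $H^1(H)=\Ext^1_A(L,H)$ be the space of derivations $L\to H$ modulo the inner ones. Since $A$ is Dedekind, $H^1$ is right exact and $H^1(H)\cong H/IH$. For $L$-families $X$ and $Y$, the space $H^1(\Hom_\Lambda(X,Y))$ classifies the $\Lambda$-split extensions of $X$ by $Y$.

\begin{lemma}\label{L:Hom}
Let $X$ and $Y$ be $L$-families.
\begin{enumerate}
\item The $A$-module $\Hom_\Lambda(X,Y)$ is the direct sum of a divisible module and a module of finite length.
\item A morphism of families which lies in the divisible part factors through a constant family.
\item Over any field $L\supseteq k$, a $\Lambda$-split extension is killed by pullback along a morphism from a constant family, and by pushout along a morphism to a constant family.
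\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Hom_\Lambda(X,Y)=\Hom_L(Y^\vee\otimes_\Lambda X,L)$. The finitely generated $A$-module $Y^\vee\otimes_\Lambda X$ is the sum of a projective module and its torsion part. This gives (1).

A morphism as in (2) is an $A$-linear map $Y^\vee\otimes_\Lambda X\to L$ which kills the torsion, so it lifts to $A$. Thus the morphism lifts along the multiplication $Y\otimes L\to Y$, where $L$ acts on the second factor. The image of the lift lies in $P_L$, for some finite-dimensional $\Lambda$-submodule $P$ of $Y$.

For (3), use $\Hom(P_L,-)=\Hom_\Lambda(P,-)$ and $\Hom(-,P_L)=\Hom_L(DP\otimes_\Lambda-,L)$.
\end{proof}

\begin{lemma}\label{L:retract}
Let $X$ and $Y$ be $L$-families, where $Y$ has no non-zero constant summand. Suppose that $V_G(Y)$ embeds in the $K_G\otimes L$-module $V_G(X)$ for every algebraic $G$. Then $Y$ is a summand of a family having a $\Lambda$-split filtration with all factors isomorphic to $X$.
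\end{lemma}

\begin{proof}
Call an element of an $A$-module a \emph{differential operator} if it is killed by a power of $I$. Choose $K_G$-linear retractions of the given embeddings. Passing to their $I$-primary components, we may assume that they are differential operators. By (\ref{L:Hom})(1), an epimorphism from $\Hom_\Lambda(X,Y)$ or $\Hom_\Lambda(Y,X)$ to a finite length module is surjective on differential operators. So the embeddings and retractions lift to $\Lambda$-linear differential operators $\alpha:Y\to X$ and $\beta:X\to Y$. Then $1-\beta\alpha$ is nilpotent. Correcting $\beta$ by a geometric series, we get $\beta\alpha=1$.

Let $\widehat X=X\otimes_L\widehat A$ be the $I$-adic completion of $X\otimes L$, regarded as a $\Lambda_L$-module through the second factor, and define $\widehat Y$ likewise. The maps $\alpha\otimes1$ and $\beta\otimes1$ are continuous, and extend to $\Lambda_L$-linear maps, again denoted by $\alpha$ and $\beta$. For large $r$, their $r$-fold commutators with $\varpi$ vanish. Hence there are $\Lambda_L$-linear maps $\alpha',\beta'$ with $\varpi^r\alpha=\alpha'\varpi$ and $\beta\varpi^r=\varpi\beta'$. Let $X'$ be the cokernel of
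$$\begin{pmatrix}\varpi^r&\alpha\varpi\beta\\0&\varpi^r\end{pmatrix}:\widehat X^2\longrightarrow\widehat X^2.$$
It is an extension of $\widehat X/\varpi^r\widehat X$ by itself, obtained by pushout from the $\Lambda$-split sequence $0\to\widehat X\to\widehat X\to\widehat X/\varpi^r\widehat X\to0$. So $X'$ has a filtration as required. The formulas $y\mapsto(\alpha y,\alpha'y)$ and $(u,v)\mapsto\beta u$ induce morphisms $Y=\widehat Y/\varpi\widehat Y\to X'\to Y$, whose composite is the identity.
\end{proof}

For the rest of this section, $\cD$ is a small category of $\Omega$-families. We say that a family over a subfield of $\Omega$ \emph{lies in $\cD$} if its extension to $\Omega$ does.

\begin{proposition}\label{P:wild}
Let $G,G'$ be algebraic, with fields $K,K'$, and let $\lambda,\lambda'$ be embeddings of these in $\Omega$ whose images generate a function field $L$. If $G_\lambda$ and $G'_{\lambda'}$ lie in $\cD$, then $\rad(G',G)\otimes_{K\otimes K'}L=0$.
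\end{proposition}

\begin{proof}
We may assume that $G$ and $G'$ are equal or non-isomorphic. Suppose that $\pi:\rad(G',G)\to L$ is a non-zero $K\otimes K'$-linear map. Let $J$ be the radical of $\End_\Lambda(G\oplus G')$, and choose $m$ maximal with $\pi(J^m(G',G))\ne0$. This image is then all of $L$.

Let $U$ and $U'$ be finite length modules over $K\otimes L$ and $K'\otimes L$. Then $\pi$ induces a map
$$\rad(G'\otimes_{K'}U',G\otimes_KU)\longrightarrow\Hom_L(L\otimes_{K'}U',L\otimes_KU).$$
Here the maps on the right are linear for the first factor $L$, and the bimodule structures come from $U$ and $U'$. Applying $H^1$ to the right side gives $\Ext^1_A(L\otimes_{K'}U',L\otimes_KU)$. Let $\widehat U$ and $\widehat U'$ be the $I$-primary parts of $L\otimes_KU$ and $L\otimes_{K'}U'$. We obtain a map
$$\pi_*:H^1(\rad(G'\otimes_{K'}U',G\otimes_KU))\longrightarrow\Ext^1_{\widehat A}(\widehat U',\widehat U),$$
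natural in $U$ and $U'$. It kills the derivations with entries in $J^{m+1}$. Since $H^1$ is right exact, it maps those with entries in $J^m$ onto the target.

Choose $U_1,U_2$ of the form $(K\otimes L)/\fm_\lambda^r$, and $U'_1,\dots,U'_4$ of the form $(K'\otimes L)/\fm_{\lambda'}^r$, with six different exponents. Then $\widehat U_i=\widehat A/\varpi^{a_i}$ and $\widehat U'_j=\widehat A/\varpi^{b_j}$. We can arrange that all $a_i,b_j>6$, that $a_2\ge a_1+2$, and that $b_{j+1}\ge b_j+2$. Choose derivations $c_{ij}$, with entries in $J^m$, such that
$$\pi_*(c_{ij})=\varpi^{i+j}\in\widehat A/\varpi^{\min(a_i,b_j)}=\Ext^1_{\widehat A}(\widehat U'_j,\widehat U_i).$$
Put $X_1=\bigoplus_iG\otimes_KU_i$, $X_2=\bigoplus_jG'\otimes_{K'}U'_j$ and $X=X_1\oplus X_2$. For $N\in R_0\fmod$, let $Z(N)$ be the $\Lambda$-module $X\otimes N$, on which $l\in L$ acts by
$$\begin{pmatrix}l&c(l)\\0&l\end{pmatrix},\qquad c=(c_{ij}\otimes C_{ij}),\qquad C=\begin{pmatrix}1&1&1&1\\1&x&y&z\end{pmatrix}.$$
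Then $Z=Z(R_0)$ is an $R_0\otimes L$-family, $Z(N)=Z\otimes_{R_0}N$, and the closed fibre of $Z$ lies in $\cD$. We show that $Z$ is triangular relative to $L$. Extending scalars to $\Omega$, this will contradict the smallness of $\cD$.

Let $f=(f_{uv}):Z(N)\to Z(N')$ be $\Lambda_L$-linear. As $c$ is radical, $V_G(f)$ and $V_{G'}(f)$ are linear for the untwisted action of $L$. Write $\alpha=V_G(f_{11})$ and $\delta=V_{G'}(f_{22})$. In the equation
$$f_{11}c(l)-c(l)f_{22}=lf_{12}-f_{12}l,$$
take radical parts and apply $\pi_*$. The right side gives an inner derivation, and the radical parts of $f_{11}$ and $f_{22}$ contribute terms in $J^{m+1}$. Hence $\alpha\,\pi_*(c)=\pi_*(c)\,\delta$.

Let $\alpha_i,\delta_j\in\Hom_L(N_L,N'_L)$ be the residues of the diagonal entries of $\alpha$ and $\delta$. For $i'<i$, the entry $\alpha_{ii'}$ acts on extensions by a multiple of $\varpi^{a_i-a_{i'}}$. For $j'<j$, the entry $\delta_{j'j}$ acts by a multiple of $\varpi^{b_j-b_{j'}}$. Thus, in position $(i,j)$ of our equation, only diagonal entries contribute to the coefficient of $\varpi^{i+j}$, and we obtain $\alpha_iC_{ij}=C_{ij}\delta_j$. So the six maps $\alpha_i,\delta_j$ coincide and are $R_0$-linear.

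Finally, filter $X$ by the powers of $\rad(X,X)$. The factors are direct sums of copies of $V_G(X)$ and $V_{G'}(X)$. Each of these is a sum of pairwise non-isomorphic uniserial modules, so its composition factors over its endomorphism algebra are one-dimensional over $L$. Refining accordingly and tensoring with $N$, we get a filtration of $Z(N)$ with factors $N_L$. The map $f$ respects these filtrations, and acts on each factor as one of the $\alpha_i,\delta_j$. So $Z$ is triangular.
\end{proof}

\begin{proposition}\label{P:onevariable}
Let $L\subseteq\Omega$ be a function field, and let $X,X'$ be $L$-families lying in $\cD$.
\begin{enumerate}
\item After a finite extension of $L$, the family $X$ is a direct sum of a constant family and families $G_\lambda[r]$, with $G$ algebraic and $G_\lambda$ in $\cD$.
\item A morphism $f:X\to X'$ with $V_G(f)=0$ for all algebraic $G$ factors through a constant family.
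\item If the $L$-family $G_\lambda$ lies in $\cD$, its $\Lambda$-split self-extensions are the multiples of $\xi$.
\item If $\Omega$ has transcendence degree one over $k$ and $G_\lambda\in\cD$, the natural sequences $0\to G_\lambda[r]\to G_\lambda[r+1]\oplus G_\lambda[r-1]\to G_\lambda[r]\to0$ are almost split in $\cD$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): By (\ref{L:summands}), we may assume that all indecomposable $\Lambda$-summands of $X$ are algebraic. After extending $L$, the family $X_0=\bigoplus_GG\otimes_{K_G}V_G(X)$ is a sum of families $G_\lambda[r]$. The corresponding $G_\lambda$ lie in $\cD$, by (\ref{L:retract}). For any two of them, (\ref{P:wild}) gives
$$H^1(\rad(G'_{\lambda'},G_\lambda))\cong\rad(G',G)\otimes_{K\otimes K'}L=0.$$
Using $\Lambda$-split filtrations, we get $H^1(\rad(X_0,X_0))=0$. By (\ref{L:retract}) again, $X$ is a summand of a family with a $\Lambda$-split filtration by copies of $X_0$. So $H^1(\rad(X_0,X))=0$.

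Identify the $\Lambda$-modules $X$ and $X_0$ so that their $L$-actions $\rho$ and $\rho_0$ agree modulo the radical. Then $\rho-\rho_0$ is a derivation into $\rad(X_0,X)$. So $\rho(l)-\rho_0(l)=\rho(l)v-v\rho_0(l)$ for a radical map $v$, and $1-v:X_0\to X$ is an isomorphism of families.

(2): The conclusion descends from a finite extension of $L$, by restriction of scalars. So we may decompose $X$ and $X'$ as in (1) and discard their constant summands. Then $f\in\rad(X,X')$. This is a direct summand of $\Hom_\Lambda(X,X')$ with zero $H^1$, so its finite length part has no $I$-torsion. Since $If=0$, the map $f$ lies in the divisible part, and (\ref{L:Hom})(2) applies.

(3): We have $H^1(\End_\Lambda(G_\lambda))=H^1(\End_K(L))=\Ext^1_{K\otimes L}(L,L)\cong L$.

(4): By (1) and (2), a non-isomorphism from an indecomposable of $\cD$ to $G_\lambda[r]$ is the sum of a morphism which factors through a constant family and one induced by a non-isomorphism of uniserial $K\otimes\Omega$-modules. The first lifts to the middle term by (\ref{L:Hom})(3), and so does the second by the theory of modules over a discrete valuation ring. The same argument applies to morphisms starting at $G_\lambda[r]$. Applying $V_G$, we see that the sequence does not split.
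\end{proof}

\begin{proposition}\label{P:anyfield}
For arbitrary $\Omega$, every non-constant indecomposable $M\in\cD$ has the form $G_\lambda[r]$, where $G$ is an algebraic $\Lambda$-module and $G_\lambda\in\cD$.
\end{proposition}

\begin{proof}
By (\ref{P:onevariable})(1), it suffices to show that $M$ is defined over a field of transcendence degree one. Let $d=\dim_\Omega M$. In the $k$-variety of $d$-dimensional $\Lambda$-modules, let $W$ be the smallest closed $GL_d$-stable subvariety with $M\in W(\Omega)$. It is irreducible. Near a general point of $W$, choose a smooth irreducible subvariety $S$ whose tangent spaces are complementary to those of the orbits. Then $GL_d\cdot S$ is open in $W$, so $M$ is isomorphic to a point of $S(\Omega)$. This point is generic in $S$, since the orbits through a proper closed subset of $S$ are not dense in $W$. So $M=X_\Omega$ for a family $X$ over $F=k(S)\subseteq\Omega$.

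If $w$ denotes the matrices defining $X$, a derivation $\partial$ of $F$ gives the self-extension of $X$ with matrices $\left(\begin{smallmatrix}w&\partial w\\0&w\end{smallmatrix}\right)$. It splits exactly when $\partial w$ is tangent to the orbit. Hence, for a separating transcendence basis $t_1,\dots,t_s$ of $F$, the derivations $\partial/\partial t_i$ give linearly independent classes $\kappa_i\in\Ext^1(M,M)$. We have $s\ge1$.

Extend the $t_i$ to a transcendence basis of $\Omega$, and let $k_i$ be the algebraic closure of the field generated over $k$ by all its members except $t_i$. We apply (\ref{P:onevariable}) with ground field $k_i$ and algebra $\Lambda_{k_i}$. Over the compositum $Fk_i$, the class $\kappa_i$ is $\Lambda_{k_i}$-split, by $v\mapsto(\partial v/\partial t_i,v)$. By (\ref{L:Hom})(3), $M$ is not defined over $k_i$. So $M$ lies in a homogeneous tube of $\cD$, as in (\ref{P:onevariable})(4).

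Suppose that the almost split sequence ending at $M$ has indecomposable middle term. By (\ref{P:onevariable})(3), every $\kappa_i$ is a multiple of its class. Hence $s=1$.

In general, let $M_1,M_2,\dots$ be the modules of the tube containing $M$. We have just seen that $M_1$ is defined over an algebraically closed subfield $\Omega_1$ of transcendence degree one. Suppose that $M_r$ is defined over $\Omega_1$. The almost split class is a pushout of every non-zero element of $\Ext^1(M_r,M_r)$, so it spans the socle of this $\End(M_r)$-module. This socle is defined over $\Omega_1$. Hence so are the middle term and its summand $M_{r+1}$, and we conclude by induction.
\end{proof}

\section{Almost split sequences}

In this section and the next two, we assume that $\cC$ is small. Let $\cG$ be the class of algebraic modules $G$ such that the $K_G$-family $G$ belongs to $\cC_{K_G}$. After localization, a realization $Z$ of $G\in\cG$ is a summand of a family filtered by the $B_\Gamma$, with $B\in\Delta$. Hence $Z\otimes_\Gamma-$ maps $\Gamma\Mod$ into $\tC$ and $\Gamma\fmod$ into $\cC$.

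The next lemma will allow us to test the almost split property on the finite set $\Delta$. Fix a family $M$ over a field and a linear form $\tr$ on $\Ext^1(M,M)$. Call a family $X$ \emph{non-degenerate for $M$} if both of the following hold: for each $0\ne\eta\in\Ext^1(M,X)$ there is $f:X\to M$ with $\tr(f\eta)\ne0$, and for each $0\ne\theta\in\Ext^1(X,M)$ there is $g:M\to X$ with $\tr(\theta g)\ne0$.

\begin{lemma}\label{L:nondeg}
The non-degenerate families are closed under summands and extensions.
\end{lemma}

\begin{proof}
Only extensions need an argument. Let $0\to X'\xrightarrow{i}X\xrightarrow{p}X''\to0$ have class $\delta$, with $X'$ and $X''$ non-degenerate. Suppose that $\eta\in\Ext^1(M,X)$ satisfies $\tr(f\eta)=0$ for all $f$. Then $p\eta=0$, so $\eta=i\eta'$. The form $f'\mapsto\tr(f'\eta')$ on $\Hom(X',M)$ vanishes on the maps which extend to $X$. So it equals $f'\mapsto\psi(f'\delta)$, for a linear form $\psi$ on $\Ext^1(X'',M)$. By the second condition for $X''$, there is $g:M\to X''$ with $\psi(\theta)=\tr(\theta g)$ for all $\theta$. By the first condition for $X'$, we get $\eta'=\delta g$. Hence $\eta=0$. The other condition is dual.
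\end{proof}

\begin{lemma}\label{L:generic}
Let $G\in\cG$ and $K=K_G$, and fix a $K$-linear form $\tr$ on $\Ext^1(G,G)$ with $\tr(\xi)\ne0$.
\begin{enumerate}
\item The $K\otimes K$-module $\overline\cK(G)$ is torsion-free.
\item For any field embedding $\lambda:K\to L$, every family in $\cC_L$ is non-degenerate for $G_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply \S3 to $\cD=\cC_{\overline K}$, which contains $G_\lambda$ for every $\lambda:K\to\overline K$. If $\overline\cK(G)$ had torsion, then $\rad(G,G)=\Hom_K(\overline\cK(G),K)$ would have a simple quotient. This is excluded by (\ref{P:wild}).

For (2), by (\ref{L:nondeg}) and extension of scalars, it suffices to show that $T_K$ is non-degenerate for $G$. Let $0\to T_K\to Y\xrightarrow{p}G\to0$ have class $\eta\ne0$. It is not $\Lambda$-split, by (\ref{L:Hom})(3), so $V_G(p)=0$. By (\ref{P:onevariable})(2), $p$ factors through a constant family. Hence $\xi p=0$, that is, $\xi=f\eta$ for some $f$. The other condition is dual.
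\end{proof}

\begin{proposition}\label{P:AR}
Each $G\in\cG$ has a realization $Z_G$ with the three properties listed in (\ref{T:structure}).
\end{proposition}

\begin{proof}
Only the third property remains. Start with a realization $Z$ whose fibres lie in $\cC$. By (\ref{L:generic})(2) and generic base change, after localizing $\Gamma$, the module $T$ is non-degenerate for every $Z_c$. By (\ref{L:nondeg}), so is every module in $\cC$. By (\ref{L:generic})(1), $\overline\cK(Z)$ is free at the generic point of the diagonal, so we may also assume that it is free at every point $(c,c)$. Fix $c$ and write $M_r=Z_c[r]$. From (\ref{E:K}), we obtain:
\begin{quote}
$(*)$ Any $\Lambda$-map $f:M_j\to M_r$ with $\overline f=0$ lifts along $M_{r+1}\to M_r$.
\end{quote}

We show by induction on $r$ that the non-split sequence
$$0\to M_r\to M_{r+1}\oplus M_{r-1}\to M_r\to0$$
is almost split in $\cC$. As $M_r$ is indecomposable, it suffices to lift each non-isomorphism $h:X\to M_r$ with $X\in\cC$ indecomposable. If $X\cong M_j$ for some $j$, this follows from $(*)$.

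Otherwise, we claim that $h$ lifts to $M_{r+1}$. Let $\zeta$ be the class of $0\to M_1\to M_{r+1}\to M_r\to0$, and suppose that $\zeta h\ne0$. By non-degeneracy, $\zeta hg\ne0$ for some $g:M_1\to X$. Using the almost split sequences starting at $M_1,\dots,M_{r-1}$, and the fact that $M_j\to M_{j-1}$ kills $M_1$, we extend $g$ step by step to a map $g':M_r\to X$. The endomorphism $hg'$ is not invertible, so $\overline{hg'}$ kills the socle of $\Gamma/\fm_c^r$. Thus $\overline{hg}=0$, and $(*)$ gives $\zeta hg=0$, a contradiction.
\end{proof}

\section{Recognizing the modules of $\cG$}

We show that $\cG$ contains the generic fibre of every realization with infinitely many fibres in $\cC$, and that it contains every generic module for $\cC$.

\begin{lemma}\label{L:top}
Let $G$ be algebraic, $K=K_G$, and $B\in\Lambda\fmod$ with $\Ext^1(G,B_K)\ne0$. There is a non-zero $\eta\in\Ext^1(G,B_K)$ such that $\eta_\lambda g=0$ for any two different embeddings $\lambda,\mu:K\to L$ and any morphism $g:G_\mu\to G_\lambda$.
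\end{lemma}

\begin{proof}
For an $L$-family $X$, we have $\Ext^1(X,B_L)=\Hom_L(\Tor_1^\Lambda(DB,X),L)$. Put $J=\rad(G,G)$. As $J$ is nilpotent, we can choose $\eta\ne0$ vanishing on $J\Tor_1^\Lambda(DB,G)$. The map $V_G(g)$ is a morphism between non-isomorphic simple $K\otimes L$-modules, so it is zero. Thus the components of the $\Lambda$-map $g$ lie in $J$, and $\eta_\lambda g=0$.
\end{proof}

\begin{proposition}\label{P:dense}
Let $Z$ be a realization of an algebraic module $G$. If $Z_c\in\cC$ for all $c$ in an infinite set $S$ of closed points, then $G\in\cG$.
\end{proposition}

\begin{proof}
Put $K=K_G$. A non-principal ultrafilter $\cU$ on $S$ gives an embedding $K\subseteq k^{\cU}$, for which $G$ and all of $\cC_K$ lie in $\cD=\cC^{\cU}$. We apply \S3 to this category. For $c\in S$, the module $Z_c\in\cC$ has a non-split self-extension. So $\Ext^1(Z_c,T)$ and $\Ext^1(T,Z_c)$ are non-zero. By generic base change, so are $\Ext^1(G,T_K)$ and $\Ext^1_\Lambda(T,G)$.

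\medskip
\noindent\emph{Step 1: Every $\Lambda$-map $P\to G$, with $P\in\Lambda\fmod$, factors through a module in $\cC$.}

Take $\eta\in\Ext^1(G,T_K)$ as in (\ref{L:top}). After localization, it is defined over $\Gamma$. Apply generic base change over $\Gamma\otimes K$ and remove finitely many points from $S$. Then $\eta_cg=0$ for each $c\in S$ and each morphism $g:G\to(Z_c)_K$.

Let $H\subseteq\Ext^1_\Lambda(P,T)$ be the sum of the spaces $\eta_c\Hom_\Lambda(P,Z_c)$, for $c\in S$. Finitely many points $c_1,\dots,c_n$ suffice to span it. Form the extension
$$0\to T\to T'\to\bigoplus_iZ_{c_i}\to0$$
with classes $\eta_{c_i}$. Then $T'\in\cC$, and $H$ is killed in $\Ext^1_\Lambda(P,T')$. By the preceding paragraph, the image $\eta'$ of $\eta$ in $\Ext^1(G,T'_K)$ is non-zero. Represent it by $0\to T'_K\to Y\xrightarrow{p}G\to0$. As in the proof of (\ref{L:generic}), the morphism $p$ factors through a constant family $Q_K$. On the other hand, for $f:P_K\to G$, we have $\eta f\in H\otimes K$, because its values at almost all points of $S$ lie in $H$. So $\eta'f=0$, and $f$ lifts to $Y$.

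Take a $K$-basis $f_1,\dots,f_s$ of $\Hom_\Lambda(P,G)$. Define $Y$, the lifts of the $f_j$, and the factorization of $p$ over a localization of $\Gamma$, and specialize at a general $c\in S$. Then $Y_c\in\cC$, and the $\Lambda$-maps
$$f'_j:P\to Y_c\to Q\subseteq Q_\Gamma\to Z$$
have the same reductions at $c$ as the $f_j$. These reductions are linearly independent. Hence the $f'_j$ also form a $K$-basis of $\Hom_\Lambda(P,G)$, which proves Step 1.

\medskip
\noindent\emph{Step 2: Construction of a family in $\cC_K$.}

Choose $0\ne\theta\in\Ext^1_\Lambda(T,G)$ killed by $\rad(G,G)$, and choose $t\in K\setminus k$. Both $\theta$ and $t\theta$ come from a finite-dimensional submodule $P_0$ of $G$. Apply (\ref{L:ML}) to $P_0$, and then apply Step 1. We obtain $B\in\cC$, a map $f_0:B\to G$, and classes $\theta_0,\theta_1\in\Ext^1_\Lambda(T,B)$ such that
$$f_0\theta_0=\theta,\qquad f\theta_1=tf\theta_0\quad\hbox{for all }f:B\to G.$$
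For the last equality, we use that $\End_\Lambda(G)$ acts on $K\theta$ through the commutative field $K$.

Let $0\to B_K\to X\to T_K\to0$ have class $\theta_1-t\theta_0$. Then $X\in\cC_K$, and $f_0$ extends to a morphism $h:X\to G$. Suppose that $h$ factors through a constant family. Then it lifts along $G\otimes K\to G$. Restricting the lift to $B$, we get $f\in\Hom_\Lambda(B,G)\otimes K$, which lifts $f_0$ and satisfies
$$0=f(\theta_1-t\theta_0)=(t\otimes1-1\otimes t)f\theta_0$$
in the free $K\otimes K$-module $\Ext^1_\Lambda(T,G)\otimes K$. So $f\theta_0=0$, and $\theta=0$, a contradiction.

By (\ref{P:onevariable})(2), we get $V_G(h)\ne0$. So the simple module $V_G(G)$ is a quotient, and hence a submodule, of the finite length $K\otimes K$-module $V_G(X)$. By (\ref{L:retract}), $G\in\cC_K$.
\end{proof}

\begin{proposition}\label{P:allgeneric}
The generic modules for $\cC$ are precisely the modules in $\cG$.
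\end{proposition}

\begin{proof}
We know that $\cG\subseteq\tC$. Let $G$ be a generic summand of $Y\in\tF(\Delta)$. As $G$ is infinite-dimensional, there is $a\in\End_\Lambda(G)$ whose residue $\overline a\in K_G$ is not in $k$. This residue is transcendental over $k$, so $G$ is a module over $\Lambda_L$, where $L=k(t)$ and $t$ acts as $a$.

Choose $0\ne g\in G$ killed by $\rad(G,G)$, and identify $\End_\Lambda(G)g$ with $K_G$. Take $P$ as in (\ref{L:ML}), for a submodule $P_0$ containing $g$ and $ag$. Put
$$W=P_L/\Lambda_L(ag\otimes1-g\otimes t),$$
and let $w\in W$ be the class of $g\otimes1$. There is a $\Lambda_L$-linear map $W\to G$ with $w\mapsto g$.

\medskip
\noindent\emph{Claim: If $\varphi:W\to Q_L$ is a morphism to a constant family, every $\Lambda$-map $Q_L\to G$ kills $\varphi(w)$.}

Let $\psi:Q\to G$ be a $\Lambda$-map. By the choice of $P$, the element $u=(\psi\otimes1)\varphi(w)$ lies in $K_G\otimes L$ and satisfies $u(\overline a\otimes1-1\otimes t)=0$. The ring $K_G\otimes L$ is a localization of $K_G[t]$, so it has no zero divisors, and $u=0$. Thus every $\psi$ kills all coordinates of $\varphi(w)$ with respect to a $k$-basis of $L$. This proves the claim.

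\medskip
The $\Lambda_L$-module $G^\sharp=\Hom_k(L,G)$ is a summand of $Y^\sharp=\Hom_k(L,Y)$. Since $\Delta$ is finite, $Y^\sharp$ has a finite filtration whose factors are direct sums of families $B_L$, with $B\in\Delta$. By induction on the length of this filtration, every finite subset of $Y^\sharp$ is contained in a submodule belonging to $\cC_L$. The canonical map $G\to G^\sharp$ is $\Lambda_L$-linear, and evaluation at $1$ is a $\Lambda$-linear retraction of it. Choose a submodule $X\in\cC_L$ of $Y^\sharp$ which contains the image of $W\to G\to G^\sharp$. Let $h:X\to Y^\sharp$ be the restriction of the projection onto $G^\sharp$.

Suppose that $G$ is not a $\Lambda$-summand of $X$. By (\ref{L:summands}), the $\Lambda$-module $X$ is the direct sum of a constant family and finitely many algebraic modules $G_j$. The restriction of $h$ to $G_j$ factors through $G^\sharp$, which is a direct sum of copies of $G$ by (\ref{R:endofinite}). So it is not a split monomorphism, and since $G_j$ is pure-injective, it is not a pure monomorphism. Therefore, for a sufficiently large submodule $X'\in\cC_L$ of $Y^\sharp$ containing $h(X)$, none of the maps $G_j\to X'$ is a split monomorphism.

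By (\ref{P:onevariable})(2), applied to $\cC_{\overline L}$, the morphism $h:X\to X'$ factors through a constant family. But the composite $W\to X\to X'\to G^\sharp\to G$ sends $w$ to $g$. This contradicts the claim.

So $G$ is a $\Lambda$-summand of $X$, and it is algebraic by (\ref{L:summands}). By (\ref{L:retract}), we have $G_\lambda\in\cC_{L'}$ for some embedding $\lambda$ of $K_G$ in a finite extension $L'$ of $L$. Restricting scalars along $\lambda$, we obtain $G\in\cC_{K_G}$.
\end{proof}

\section{The genus of a generic module}

Fix $G\in\cG$, put $K=K_G$, and let $C$ be the smooth projective curve with function field $K$. As $\xi\ne0$ and $G\in\cC_K$, we can fix $B\in\Delta$ with $\Ext^1(G,B_K)\ne0$. We will construct an extension of $G_{\lambda_1}\oplus\dots\oplus G_{\lambda_n}$ by $B$ which determines the divisor class of $\lambda_1+\dots+\lambda_n$, up to a class defined over $k$.

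Choose a $\Lambda$-stable vector bundle $\mathcal Z$ on $C$ with generic fibre $G$. For a family $Y$ over a field $L$, apply $\Hom_{\Lambda_L}(-,\mathcal Z_L)$ to a projective resolution of $Y$. Let $\cH(Y)$ and $\cE(Y)$ be the cohomology sheaves in degrees $0$ and $1$. They are coherent on $C_L$ and commute with extension of $L$, and $\cH(Y)$ is a vector bundle.

Put $F=\Frac(K\otimes K)$, with its two embeddings $\mu,\lambda:K\to F$, and define
$$N_B=\{\eta\in\Ext^1(G,B_K)\mid f_\mu\eta_\lambda=0\hbox{ for all }f\in\Hom_\Lambda(B,G)\}.$$

\begin{lemma}\label{L:pairing}
\begin{enumerate}
\item There is a divisor $D_0>0$ on $C$ such that the torsion of $\cE(G)$ is the sum of a sheaf killed by $\cO(-D_0)$ and a sheaf of length one at the diagonal point of $C_K$. Restriction to that point maps the second sheaf isomorphically onto $K\xi$.
\item We have $N_B\ne0$. There is a $K$-bilinear pairing $\Hom_\Lambda(B,G)\times N_B\to K$ with $f\eta=\langle f,\eta\rangle\xi$, and $\langle-,\eta\rangle\ne0$ for $\eta\ne0$.
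\end{enumerate}
\end{lemma}

\begin{proof}
The points of $C_K$ outside the spectrum of $A=K\otimes K$ are the points of $C(k)$. Over $A$, the complex defining $\cE(G)$ is dual to a complex of projectives with zeroth homology $\cK(G)$. So its first cohomology has torsion $\Ext^1_A(\cK(G),A)$, which is $A/I$ by (\ref{L:generic})(1). After localization at $I$, the sequence $0\to G\otimes K\xrightarrow{\varpi}G\otimes K\to G\to0$ gives a torsion class which restricts to a non-zero multiple of $\xi$. This proves (1).

The class $\eta$ of (\ref{L:top}) satisfies $f_\mu\eta_\lambda g=0$ for all $g:G_\mu\to G_\lambda$. As $G_\lambda$ is non-degenerate for $G_\mu$, we get $\eta\in N_B$. In general, $\eta\in N_B$ means that the connecting map $\cH(B)_K\to\cE(G)$ of $\eta$ has torsion image. So the pairing exists by (1). Its last property holds because $B_K$ is non-degenerate for $G$.
\end{proof}

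For an integer $m$, let $\cH_m(Y)$ be the quotient of $\cH(Y)$ by the saturation of the sum of the images of all maps $\cO(-mD_0)\to\cH(Y)$. The functor $\cH_m$ is additive and commutes with extension of the field.

Take a non-zero subspace $N\subseteq N_B$, with basis $\nu_1,\dots,\nu_a$. Given $n$, let $L$ be the field of fractions of the polynomial ring $K^{\otimes n}[y_{is}]$, where $1\le i\le n$ and $1\le s\le a$. We regard the $n$ embeddings $\lambda_i:K\to L$ also as points of $C(L)$. The classes $\eta_i=\sum_sy_{is}(\nu_s)_{\lambda_i}$ define an extension in $\cC_L$
\begin{equation}\label{E:Y}
0\longrightarrow B_L\xrightarrow{\ \iota\ }Y\longrightarrow\bigoplus_{i=1}^nG_{\lambda_i}\longrightarrow0.
\end{equation}

\begin{lemma}\label{L:det}
There is $m$ such that, for all large $n$, the bundle $\cH_m(Y)$ has rank $a$ and determinant $\mathcal M_L(-\lambda_1-\dots-\lambda_n)$, for some line bundle $\mathcal M$ on $C$.
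\end{lemma}

\begin{proof}
Let $\mathcal P\subseteq\cH(B)$ be the subbundle with generic fibre $N^\perp$. Then $\mathcal Q=\cH(B)/\mathcal P$ has rank $a$. From (\ref{E:Y}), we get an exact sequence
$$0\to\bigoplus_i\cH(G_{\lambda_i})\to\cH(Y)\to\cW\to0,$$
where $\cW$ is the kernel of $\cH(B)_L\to\bigoplus_i\cE(G_{\lambda_i})$. By (\ref{L:pairing}), $\cW$ contains $\mathcal P_L(-D_0)$, and away from $D_0$ it is defined by the $n$ conditions $\langle f(\lambda_i),\eta_i\rangle=0$. Let $\cW'$ be its image in $\mathcal Q_L$. Away from $D_0$, the sheaf $\mathcal Q_L/\cW'$ has length one at each $\lambda_i$ and is zero elsewhere. So $\cW'$ has the stated rank and determinant. We show that $\cH_m(Y)=\cW'$.

Choose $m$, independently of $n$, such that $\cH(G)(mD_0)$ and $\mathcal P((m-1)D_0)$ are generated by global sections, and the former has no higher cohomology. Then the kernel of $\cH(Y)(mD_0)\to\cW'(mD_0)$ is generically generated by its global sections.

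It remains to see that $\cW'(mD_0)$ has no sections. The sections of $\mathcal Q_L(mD_0)$ satisfying the first $i-1$ conditions form a space defined over the subfield generated by the first $i-1$ pairs $(\lambda_j,\eta_j)$. The pair $(\lambda_i,\eta_i)$ is generic over this subfield. So, if this space is non-zero, the $i$-th condition lowers its dimension. No section survives once $n\ge\dim_kH^0(\mathcal Q(mD_0))$.
\end{proof}

\begin{proposition}\label{P:genus}
The genus of $C$ is at most one.
\end{proposition}

\begin{proof}
Take $a=1$ and $n$ large. As $\cH_m(Y)$ is a line bundle, $\cH_m(Y_{\overline L})=\cH_m(Y')$ for one indecomposable summand $Y'$ of $Y_{\overline L}$. By (\ref{P:anyfield}), $Y'$ is defined over a field of transcendence degree at most one. By (\ref{L:det}), so is the class of $\lambda_1+\dots+\lambda_n$. But, for large $n$, this class is the generic point of $\mathrm{Pic}^n(C)$, whose dimension is the genus of $C$.
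\end{proof}

\begin{proposition}\label{P:rational}
If $\Ext^1_\Lambda(B,B)=0$, then $C$ is rational.
\end{proposition}

\begin{proof}
Take $N=N_B$ and $n$ large. We will move $\lambda_1$ to first order, without moving the other $\lambda_i$ and without changing $Y$.

By (\ref{L:pairing}), there is $f:B_L\to G_{\lambda_1}$ with $f\eta_1=\xi$. By the definition of $N_B$, we have $f\eta_i=0$ for $i\ne1$. Our hypothesis allows us to lift $f$ to $f':B_L\to Y$. Over the dual numbers $L[\varepsilon]$, consider the monomorphism
$$\iota'=\iota+\varepsilon f':B_{L[\varepsilon]}\longrightarrow Y_{L[\varepsilon]}.$$
Its cokernel is the first order deformation of $\bigoplus_iG_{\lambda_i}$ whose class has entry $\pm\xi$ in position $(1,1)$ and zeros elsewhere. So it is $\bigoplus_iG\otimes_{K,\lambda'_i}L[\varepsilon]$, where $\lambda'_1=\lambda_1+\varepsilon\partial_1$ for a non-zero derivation $\partial_1$, and $\lambda'_i=\lambda_i$ for $i>1$. The resulting extension has classes
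$$\eta'_i\in\Ext^1(G,B_K)\otimes_{K,\lambda'_i}L[\varepsilon],$$
which lift the $\eta_i$.

We claim that $\eta'_i\in N_B\otimes_KL[\varepsilon]$. Put $L'=\Frac(K\otimes L)$, and let $\mu:K\to L'$ be the embedding of the first factor. Every morphism $B_{L'}\to G_\mu$ extends along $\iota$. By Nakayama's lemma, every morphism $B_{L'[\varepsilon]}\to(G_\mu)_{L'[\varepsilon]}$ extends along $\iota'$. Hence $h_\mu\eta'_i=0$ for all $h:B\to G$. Now $N_B$ is the kernel of a $K$-linear map to an $F$-vector space. We have shown that this map kills $\eta'_i$ after base change along $(\mu,\lambda'_i):F\to L'[\varepsilon]$. The map $F\otimes_KL[\varepsilon]\to L'[\varepsilon]$ is injective, since it is a map of free $L[\varepsilon]$-modules which is injective modulo $\varepsilon$. The claim follows.

The $\lambda'_i$ and the coordinates of the $\eta'_i$ therefore define a ring morphism $1+\varepsilon\partial:L\to L[\varepsilon]$. The base change of $Y$ along it is the trivial deformation $Y_{L[\varepsilon]}$. Equivalently, there is a $\Lambda$-map $\nabla:Y\to Y$ with $\nabla(ly)=l\nabla(y)+\partial(l)y$.

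This connection along $\partial$ induces one on $\cH(Y)$. Since $D_0$ is defined over $k$, the latter preserves $H^0(\cH(Y)(mD_0))$, so it descends to $\cH_m(Y)$ and to its determinant. By (\ref{L:det}), the first order deformation $\cO(\lambda'_1+\dots+\lambda'_n)$ is trivial. Its class in $H^1(C_L,\cO)$ is represented by a principal part with just one pole, a simple one at $\lambda_1$. Hence $C_L$ has a rational function with a single simple pole, and its genus is zero.
\end{proof}

\section{Generic modules for $\cC(\Delta)$}

\noindent{\bf Proof of (\ref{T:structure}).} By (\ref{L:notsmall}), the category $\cC$ is small. Apply (\ref{P:allgeneric}) and (\ref{P:AR}).\hfill$\square$

\medskip
\noindent{\bf Proof of (\ref{T:main}).} By (\ref{L:notsmall}), it suffices to assume that $\cC$ is small and to prove all the assertions. Condition (4) follows from (\ref{P:allgeneric}). Fix a realization $Z_G$ as in (\ref{P:AR}) for each isoclass in $\cG$.

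Let $\Sigma$ be the set of isoclasses of $d$-dimensional indecomposables of $\cC$, and let $\Sigma_G$ be the subset of those of the form $(Z_G)_c[r]$. We claim that finitely many sets $\Sigma_G$ cover almost all of $\Sigma$. Otherwise, some non-principal ultrafilter $\cU$ on $\Sigma$ contains no $\Sigma_G$. The ultraproduct of the modules in $\Sigma$ is a non-constant indecomposable of $\cC^{\cU}$. By (\ref{P:anyfield}), it has the form $G_\lambda[r]$ with $G_\lambda\in\cC^{\cU}$. By (\ref{R:ultra}), a realization of $G$ has infinitely many fibres in $\cC$, so $G\in\cG$ by (\ref{P:dense}). Applying (\ref{R:ultra}) to $Z_G$, we get $\Sigma_G\in\cU$, a contradiction.

If $\Sigma_G\ne\emptyset$, the endolength of $G$ divides $d$, so the last assertion of the theorem follows. For fixed $r$, the modules $(Z_G)_c[r]$ are the fibres of $Z_G\otimes_{\Gamma_G}(\Gamma_G\otimes\Gamma_G)/I^r$, where $I$ is the ideal of the diagonal. This bimodule is free over a localization of $\Gamma_G$. Hence $\cC$ is tame. It is then not wild, by the dimension argument in (\ref{L:notsmall}).

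Finally, let $\Sigma_{G_1},\dots,\Sigma_{G_s}$ cover almost all of $\Sigma$, and let $G\in\cG$ have endolength $d$. Infinitely many fibres of $Z_G$ lie in one set $\Sigma_{G_j}$. An ultraproduct of them gives an isomorphism $G_\lambda\cong(G_j)_\mu[r]$. As $\Lambda$-modules, these are direct sums of copies of $G$ and of $G_j$, so $G\cong G_j$. By (\ref{P:allgeneric}), $\cC$ is generically tame.\hfill$\square$

\medskip
\noindent{\bf Proof of (\ref{T:genus}).} Items (1) and (2) follow from (\ref{P:genus}), (\ref{P:rational}) and the preceding proof.

Let $E$ be an elliptic curve with origin $p$, and write $(n)$ for the twist by $\cO(np)$. Start with $F_0=\cO\oplus k(p)$. Choose $0<n_0<n_1<n_2$ successively, so that $F_i(n_i)$ is generated by global sections and $H^1(F_j(n_i))=0$ for $j\le i$, where $F_{i+1}$ is the kernel of
$$\cT_i:=H^0(F_i(n_i))\otimes\cO(-n_i)\longrightarrow F_i.$$
Put $\cT=\bigoplus_{i=0}^2\cO(-n_i)$, $\Lambda=\End(\cT)^{op}$, $\Phi=\Hom(\cT,-)$ and $\Delta=\{\Phi\cO,\Phi k(p)\}$.

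For $i,j\le2$, the map $H^0(\cT_i(n_j))\to H^0(F_i(n_j))$ is onto. This holds by construction if $j=i$, because $H^1(F_{i+1}(n_j))=0$ if $j>i$, and because the target is zero if $j<i$. Hence $\Phi\cT_2\to\Phi\cT_1\to\Phi\cT_0\to\Phi F_0\to0$ is the beginning of a projective resolution. It follows that $\cT\otimes_\Lambda\Phi F_0=F_0$ and $\Tor_1^\Lambda(\cT,\Phi F_0)=0$. We also have $\Ext^1(\cT,F_0)=0$. By the five lemma, $\Phi$ and $\cT\otimes_\Lambda-$ are inverse equivalences between $\cC(\Delta)$ and the closure of $\{\cO,k(p)\}$ under extensions and summands. The same holds after any extension of $k$.

The sheaves in this closure have non-negative degree. By Riemann--Roch, finitely many pairs of rank and degree correspond to each dimension in $\cC(\Delta)$. The indecomposable sheaves of given rank and degree form one flat family over $E$, see \cite{At,O}. So $\cC(\Delta)$ is tame, and it is generically tame by (\ref{T:main}).

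For any point $q\ne-q$, there is an exact sequence
$$0\to\cO\to\cO(q)\oplus\cO(q')\to\cO(2p)\to0,$$
where $q'$ is the point $-q$. So $\Phi\cO(q)\in\cC(\Delta)$. If a family over a rational algebra contained infinitely many of these modules, then applying $\cT\otimes_\Lambda-$ would give a non-constant rational map from $\mathbb P^1$ to $\mathrm{Pic}^1(E)\cong E$. So $\cC(\Delta)$ is not rationally tame.

Now let $q$ be the generic point and $L=k(E)$. The family $X=\Phi\cO(q)\in\cC_L$ has only scalar endomorphisms, and $X_{\overline L}$ is not constant. By (\ref{P:anyfield}), $X_{\overline L}\cong G_\lambda$ for an algebraic module $G$. This is a $\Lambda$-summand of $X$, so $G\in\tC$. The field $K_G$ acts through $\lambda$ on the one-dimensional $L$-space $V_G(X)$, so $\lambda(K_G)\subseteq L$. Conversely, $\cO(q)\cong\cT\otimes_\Lambda G_\lambda$ is defined over $\lambda(K_G)$, and hence so is $q$. Thus $K_G\cong k(E)$.\hfill$\square$

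\medskip
\noindent{\bf Proof of (\ref{C:Gorenstein}).} Let $n$ be the self-injective dimension of $\Lambda$. The Gorenstein projective modules are the summands of $n$-th syzygies, and they are closed under direct sums and extensions, see \cite[Chapter 10]{EJ}. Let $\Delta$ consist of the indecomposable projectives and the $n$-th syzygies of the simple modules. By the horseshoe lemma, applied to radical filtrations, $\tC(\Delta)$ is the category of all Gorenstein projective modules, and $\cC(\Delta)$ is that of the finite-dimensional ones. Apply (\ref{T:main}).\hfill$\square$

\begin{remark}\label{R:infinite}
Identify the $k[x]$-modules with the Kronecker modules whose first arrow is invertible, and let $\Delta$ be the infinite set of simple $k[x]$-modules. Then $\tC(\Delta)$ consists of torsion $k[x]$-modules, so it contains no generic module. But $\cC(\Delta)$ has infinitely many indecomposables of dimension two. So the last assertion of (\ref{T:main}) fails for infinite sets.
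\end{remark}

\end{document}
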